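# Bounded Treewidth, Petri Nets, and Excluded Ladders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bounding the treewidth of execution graphs is the standard way to make systems with several stacks or queues decidable. Petri net counters are the standard way to model unboundedly many finite-state threads. We determine exactly when the two can be combined.

We prove a dichotomy for all MSO-definable classes of execution graphs of bounded treewidth. If the class contains arbitrarily large *ladders*, then adding counters makes even safety undecidable. Otherwise, reachability with counters is decidable and downward closures are computable. One can decide which case holds. The core of the proof is a structure theorem: a graph of bounded treewidth without a large ladder has a decomposition that respects the flow of time.

As an application, ordered and phase-bounded multi-pushdown automata remain decidable with counters, whereas scope-bounded ones do not.

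## 1 Introduction

**Stacks and counters.** A concurrent program can be infinite-state because its threads recurse, or because there are unboundedly many of them. A fixed number of recursive threads is modeled by a multi-pushdown automaton (MPDA). An unbounded number of finite-state threads is modeled by a Petri net, whose counters record how many threads are in each local state. These counters cannot become negative and cannot be tested for zero.

**Bounded treewidth.** To make MPDA decidable, one restricts their executions, for example to context-bounded [16], phase-bounded [11], ordered [6] or scope-bounded [12] ones. Following Madhusudan and Parlato [15], such restrictions are understood as classes of graphs that have bounded treewidth and are definable in monadic second-order logic (MSO).

Aiswarya, Baumann, Saivasan, Schütze and Zetzsche [1] identified the word languages of such systems, under bounded special treewidth, as the multiple context-free languages. They deduced that safety is decidable when these systems are spawned dynamically, provided each is interrupted only boundedly often.

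**Adding counters.** Much less is known when the system may interact with the counters without restriction. The flow of tokens has unbounded treewidth, and even the case of one stack was settled only recently [10]. Without counters, the boundary is clear: an MSO-definable class of bounded degree is decidable exactly if it has bounded treewidth [8, 19]. We determine the corresponding boundary with counters.

**Contributions.** Our *first main result* is a structure theorem for linearly ordered graphs. We introduce a parameter, *alignment width*, and an obstruction, the *ladder*. A graph of bounded treewidth has small alignment width or contains a large ladder.

Our *second main result* is that this alternative is the boundary of decidability. Ladders let counters simulate zero tests, while bounded alignment width makes reachability decidable. We can also decide which side a given class is on.

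**Applications.** We classify the four restrictions above: only scope-bounding becomes undecidable. On the decidable side, we compute downward closures of the languages of systems with counters.

**Structure of the paper.** Sections 2 and 3 contain the definitions and results. We prove the structure theorem in Section 4, undecidability in Section 5 and decidability in Section 6. Section 7 treats MPDA, and Appendix A proves an auxiliary result on branching counter systems.

**Related work.** Petri net reachability remains decidable with hierarchical zero tests [17], under finite-index context-free control [3], with one stack [10], and with branching [5]. Each of these results concerns one model, whereas we classify all MSO-definable ones of bounded treewidth.

The structure theorem uses the linked decompositions of Geelen, Gerards and Whittle [9], which go back to Thomas [21]. It also uses idempotent embedding maps, as [1] does for grammars.

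Appendix A is included because the published results do not cover the model needed in Section 6. It adapts Leroux's semilinear invariants [13] as extended to branching systems by Bizière, Leroux and Sutre [4, 5]. In particular, attractors, and the plan of absorbing the interior of a cone before its faces, come from [5]. The order on runs follows [14], with Friedman's gap condition [20]. Its use for unboundedness follows [2].

## 2 Preliminaries

**Graphs.** As in [1], executions are *lo-graphs*. An lo-graph is a finite nonempty set $V$ with the successor relation of a linear order and finitely many further unary and binary relations. Its *edges* are the pairs of distinct vertices related by some binary relation, including successor. Treewidth refers to this undirected graph.

An edge *crosses* $X\subseteq V$ if exactly one of its ends lies in $X$. Let $\mu(X)$ be the largest number of pairwise disjoint edges crossing $X$. By König's theorem, some $\mu(X)$ vertices cover all crossing edges.

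We use three standard facts [8]. Having treewidth at most $t$ is MSO-definable. On graphs of bounded treewidth, MSO can quantify over sets of edges. MSO properties of a graph interpreted in a tree can be checked by a computable tree automaton.

**Systems with counters.** A *system* consists of a finite set of *actions* $A\subseteq(\Sigma\cup\{\varepsilon\})\times\mathbb Z^c$ and an MSO sentence $\varphi$ about $A$-labeled lo-graphs. An *execution over a class $\mathcal K$* is a graph of $\mathcal K$ with a labeling that satisfies $\varphi$, such that the vectors sum to a nonnegative vector on every prefix of the order.

The *safety problem* asks whether an execution exists, where $\varphi$ may demand that an error occurs. The *reachability problem* asks for an execution with total sum zero. The words spelled by executions with total sum zero form the *language* of the system. Its *downward closure* is the regular set of their scattered subwords.

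**Alignment width.** An *aligned $k$-decomposition* is a rooted tree with leaf set $V$ whose inner nodes have one or two children. Each node $x$ has a *level* $\lambda(x)\in[1,k]$. The set $V_x$ of leaves below $x$ is partitioned into $k$ possibly empty intervals $V_x^1,\dots,V_x^k$, its *slots*. We require:

- **(D1)** Every slot lies within a slot of the parent, and the root has one nonempty slot.
- **(D2)** $\mu(V_x)\le k$ for all $x$.
- **(D3)** If $x$ is below $y$, both have the same level, and no node between them has a smaller level, then $V_x^i\subseteq V_y^i$ for all $i$.

The *alignment width* is the least such $k$. Conditions (D1) and (D2) describe a derivation of a multiple context-free grammar. Condition (D3) says that recursion within one level keeps each entry in its place.

**Ladders.** A *rail* is an interval directed forward or backward. Given disjoint rails, a *front* is a union of initial segments, one of each rail and possibly empty.

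A *ladder of size $n\ge1$* consists of disjoint rails and a *height* $h(v)\in[0,n]$ for each rail vertex, nondecreasing along each rail. A *rung* is an edge between rail vertices whose heights differ by at most one. A front is *proper* if it contains all vertices of height $0$ and none of height $n$. We require that **every proper front is crossed by $n$ disjoint rungs**.

A class is *ladder-free* if, for every $m$, its ladders with $m$ rails have bounded size.

## 3 Main results

**Theorem 3.1.** *For an MSO-definable class $\mathcal K$ of lo-graphs of bounded treewidth, the following are equivalent.*

1. *Downward closures of systems over $\mathcal K$ are computable.*
2. *Reachability is decidable for systems over $\mathcal K$.*
3. *Safety is decidable for systems over $\mathcal K$.*
4. *$\mathcal K$ is ladder-free.*
5. *$\mathcal K$ has bounded alignment width.*

Classes of bounded degree and unbounded treewidth are undecidable even without counters [8, 19]. Hence this classifies every MSO-definable restriction of MPDA. Theorem 3.1 follows from three results.

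**Theorem 3.2.** *For all $t,n$ there is a $k$ such that every lo-graph of treewidth at most $t$ has alignment width at most $k$ or contains a ladder of size $n$ with at most $3t+3$ rails.*

**Theorem 3.3.** *Safety is undecidable over every class of bounded treewidth that is not ladder-free.*

**Theorem 3.4.** *Given $k$ and a system over the lo-graphs of alignment width at most $k$, one can decide reachability and compute the downward closure of its language.*

These give (4)⇒(5), (3)⇒(4) and (5)⇒(1), and (1)⇒(2) is clear. For (2)⇒(3), allow actions to produce fewer tokens than prescribed. Omitting the tokens that are never consumed turns any execution into one with sum zero, and restoring omitted tokens preserves nonnegativity.

The dichotomy is effective, and it separates the usual restrictions of MPDA.

**Theorem 3.5.** *Given an MSO sentence and $t$, one can decide whether its models of treewidth at most $t$ form a ladder-free class.*

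**Theorem 3.6.** *For ordered, phase-bounded and context-bounded MPDA with counters, reachability is decidable and downward closures are computable. For scope-bounded MPDA with two stacks and four counters, safety is undecidable.*

## 4 Ladder-free classes have bounded alignment width

We prove Theorem 3.2. The idea is to take a linked decomposition for a cost function in which successor edges are expensive. If this decomposition keeps cutting more successor edges than necessary, then every alternative must cut many other edges. These edges will be the rungs.

Fix a graph of treewidth at most $t$ with at least two vertices. Let $\rho(X)$ be the number of maximal intervals of $X$, and $\sigma(X)$ the number of successor edges crossing $X$. Put
$$f(X)=n\,\sigma(X)+\mu(X),\qquad w=(2n+1)(t+1).$$

**Linked decompositions.** The function $f$ is symmetric and submodular. For $\sigma$ this is standard. For $\mu$ (see [18]), note that $\mu(X)$ is the least order $|A\cap B|$ of a separation $(A,B)$ with $X\subseteq A$ and $V\setminus X\subseteq B$. Two separations can be replaced by $(A\cap A',B\cup B')$ and $(A\cup A',B\cap B')$ without changing the total order.

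Take a binary tree decomposition and attach each vertex as a leaf at one of its bags. This yields a binary tree with leaf set $V$ and $\mu(V_x)\le t+1$. As $\sigma\le2\mu$, we have $f(V_x)\le w$ throughout.

**Fact 4.1** ([9, Theorem 2.1]). *Let $f$ be integer-valued, symmetric and submodular. If some binary tree with leaf set $V$ has $f(V_x)\le w$ at all nodes, then some such tree is* linked*: for non-root nodes $x$ below $y$, the minimum of $f$ over the sets between $V_x$ and $V_y$ is attained at a node on the path from $x$ to $y$.*

For $X\subseteq Y$, number the maximal intervals of both sets from left to right. The *embedding map* sends each interval of $X$ to the interval of $Y$ that contains it.

**Lemma 4.2.** *There is an $L$, depending only on $t$ and $n$, with the following property. Suppose that*

- *the sets $X_0\subseteq\dots\subseteq X_L$ have the same value of $\rho$ and the same value $f\le w$,*
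- *no set between $X_0$ and $X_L$ has a smaller value of $f$, and*
- *no embedding map from $X_i$ to $X_j$ with $i<j$ is injective.*

*Then there is a ladder of size $n$ with at most $3t+3$ rails.*

*Proof.* Choose minimum covers $C_i$ of the edges crossing $X_i$. By Ramsey's theorem and the sunflower lemma, we can pass to a subchain $X_0,\dots,X_{3n+4}$ with three further properties:

- all embedding maps equal one map $\eta$;
- any two of the covers intersect in the same set $C$;
- the sets agree on whether they contain the first vertex, and likewise the last.

Then $\sigma(X_i)$ and $b=\mu(X_i)$ are constant. The map $\eta$ is idempotent, so its image consists of $r<\rho(X_0)$ fixpoints. Let $Y_i$ be the union of the intervals of $X_i$ indexed by fixpoints. Then $X_{i-1}\subseteq Y_i\subseteq X_i$.

Each interval of $Y_{3n+4}$ extends one interval of $Y_1$ to the left and to the right. The nonempty extensions, directed away from $Y_1$, are the rails. There are at most $2r\le\sigma(X_0)\le w/n\le3t+3$ of them. The height of a rail vertex is the number of sets among $Y_4,Y_7,\dots,Y_{3n+1}$ that miss it.

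An edge avoiding $C$ crosses at most two of the $X_i$, since the sets $C_i\setminus C$ are disjoint. An edge crossing both $Y_i$ and $Y_{i+3}$ crosses $X_i$, $X_{i+1}$ and $X_{i+2}$. Hence
$$\text{an edge avoiding $C$ crosses at most one of } Y_1,Y_4,\dots,Y_{3n+4}.\tag{1}$$

Let $Z$ be a proper front and $Z'=Y_1\cup Z$. Then $Y_4\subseteq Z'\subseteq Y_{3n+1}$, and $Z'$ has $r$ intervals. So $\sigma(Z')\le\sigma(X_0)-2$. Since $f(Z')\ge f(X_0)$, we get $\mu(Z')\ge b+2n$.

As $|C|\le b$, at least $2n$ disjoint edges cross $Z'$ and avoid $C$. By (1), their ends lie in $Y_{3n+4}\setminus Y_1$ and differ in height by at most one. They are therefore rungs crossing $Z$. ∎

*Proof of Theorem 3.2.* Suppose there is no such ladder, and take the tree from Fact 4.1. The slots of $x$ are the maximal intervals of $V_x$ from left to right, followed by empty slots. This gives (D1) and (D2) for $k\ge w$.

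Let $\pi(x)=(f(V_x),\rho(V_x))$, ordered lexicographically. Walk upward from $x$ until a node with smaller $\pi$ is met. Let $x=x_0,x_1,\dots$ be the nodes with value $\pi(x)$ on this walk. Let $d(x)$ count the $i$ for which the embedding map from $V_{x_i}$ to $V_{x_{i+1}}$ is not injective.

A composition of self-maps of a finite set is injective only if every factor is. Hence linkedness and Lemma 4.2 give $d(x)<L$.

Use the boundedly many pairs $(\pi(x),d(x))$, ordered lexicographically, as levels. Suppose $x$ and $y$ satisfy the premise of (D3). Then $y$ is some $x_j$, and $d(x)=d(y)$ shows that the embedding map from $V_x$ to $V_y$ is injective. As it preserves order, it is the identity. This is (D3). ∎

## 5 Ladders make safety undecidable

A Petri net counter certifies that a quantity is at least zero. For a zero test, we must also certify that it is at most zero. We do so by routing the quantity as a flow that can advance only along rungs.

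Let $m$ be least such that $\mathcal K$ has arbitrarily large ladders with $m$ rails. Fix $n_0\ge1$ such that $\mathcal K$ has no ladder of size $n_0$ with fewer rails. Consider a ladder in $\mathcal K$ with $m$ rails and size $n>2n_0$. We may assume that rail 1 is directed forward, since reversing all rails and heights gives a ladder again.

A *window* consists of the rail vertices with heights in some $[a,a+n_0]\subseteq[0,n]$. We use the following observation.

(∗) If a front contains all vertices of height at most $a$ and none of height at least $b$, then the rungs crossing it have their heights in $[a,b]$.

**Lemma 5.1.** *Every window meets every rail. For each partition of the rails into two nonempty groups, it contains $n-2n_0$ disjoint rungs between the groups.*

*Proof.* For $m=1$, this follows from (∗). Otherwise, clip all heights to $[a,a+n_0]$. Neither group forms a ladder of size $n_0$. So each has a front as in (∗), with $b=a+n_0$, that is crossed by fewer than $n_0$ disjoint rungs within the group.

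The union of the two fronts is crossed by $n$ disjoint rungs. At least $n-2n_0$ of them join the groups, and they lie in the window by (∗). ∎

A *transport* is an integral flow that moves along rungs, in either direction, and along rails *against* their direction. At each vertex, at most one unit may enter by a rung and at most one may leave by a rung. Put $\Delta=m(n_0+1)+1$.

**Lemma 5.2.** *Let $u,v$ lie on rail 1 with $\Delta\le h(u)<h(v)\le n-\Delta$, and let $0\le y\le n-2n_0$. There is a transport of value $y$ from $u$ to $v$ within the heights $[h(u)-\Delta,\,h(v)+\Delta]$ that sends at most $y$ units along each rail edge.*

*Proof.* Call this range of heights $[a,b]$. Give each vertex $x$ in the range arcs $x^{\rm in}\to x\to x^{\rm out}$ of capacity one. Give infinite capacity to $x^{\rm out}\to z^{\rm in}$ for each rung $xz$, and to the arcs against the rails.

The source side of a finite cut, together with all vertices below height $a$, determines a front $Z$ that contains $u$ but not $v$. It suffices to find $n-2n_0$ disjoint rungs in the range that cross $Z$, as each contributes a unit to the cut.

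If $Z$ contains all vertices of height $a$ and none of height $b$, use (∗).

Suppose that $Z$ misses a vertex of height $a$ on some rail $\tau$. There are $m$ disjoint windows strictly between heights $a$ and $h(u)$. In all of them, rail 1 is inside $Z$ and $\tau$ is outside. Every other rail is split by $Z$ in at most one of them. So in some window, each rail is entirely inside or entirely outside $Z$, and Lemma 5.1 supplies the rungs. The case where $Z$ contains a vertex of height $b$ is symmetric.

The max-flow min-cut theorem gives the transport. Removing cycles gives the last assertion. ∎

*Proof of Theorem 3.3.* We reduce from the question whether a two-counter machine halts with both counters zero.

**The system.** The sentence guesses $m$ rails, the first directed forward. It marks some vertices of rail 1 with transitions that form a path from the initial to the halting state.

We treat the two machine counters separately. Let $\delta(v)\in\{-1,0,1\}$ be the effect of vertex $v$ on the counter in question. The sentence guesses two sets of directed edges, each of indegree and outdegree at most one. Counting degrees in both sets together, let
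$$g(v)=\mathrm{out}(v)-\mathrm{in}(v)-\delta(v).$$
We require:

- (a) the sum of $\delta$ on every initial segment of rail 1 is nonnegative;
- (b) the sum of $g$ on every initial segment of every rail is nonnegative;
- (c) for each zero test $v$ of this counter, some front ends at $v$ on rail 1 and is crossed by no guessed edge.

Condition (c) is expressible in MSO. Counters enforce (a), and (b) on forward rails.

For a backward rail $\tau$, we use two counters. The first adds $-g$ on $\tau$. The second adds $g$ on $\tau$ and also takes a *loan*: for a guessed matching, it adds $1$ at the earlier end and $-1$ at the later end of each edge. The final value of the second counter shows $g(\tau)\ge0$. The first shows that $g$ has sum at most zero on the complement of each initial segment. Together they enforce (b).

**Soundness.** If $Z$ is the front for a zero test, then $0\le g(Z)=-\delta(Z)\le0$. So every zero test is correct, and the machine halts.

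**Completeness.** Take a halting run of length $\ell$, with counter values $y_0,\dots,y_\ell\le\ell$, and a sufficiently large ladder. Place the transitions at vertices $v_1,\dots,v_\ell$ of rail 1 whose heights increase in steps larger than $2\Delta$.

Transport $y_i$ units from $v_i$ to $v_{i+1}$ by Lemma 5.2. Transports of the same parity use disjoint heights, so their rungs give the two edge sets. By flow conservation, the sum of $g$ on an initial segment equals the flow entering that segment along its rail. It lies in $[0,2\ell]$ and is zero for a whole rail.

At a zero test $v_i$, both adjacent transports are empty. Every other transport lies entirely below or entirely above height $h(v_i)$. This gives (c).

It remains to provide the loans, which are needed only if $m\ge2$. By Lemma 5.1, each window contains, for each rail, either $2\ell$ disjoint rungs to earlier rails or $2\ell$ to later rails. Among $2^m+1$ widely spaced windows, two offer the same choice for every rail. Place the whole simulation between these two.

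For a backward rail, use its rungs in the lower window if they lead to earlier rails, and those in the upper window otherwise. In both cases, the loan is open throughout the part of the rail used by the simulation. ∎

*Proof of Theorem 3.5.* By Theorems 3.1 and 3.2, it suffices to consider ladders with at most $3t+3$ rails.

Given rails, an edge set $F$ and a rail vertex $v$, let $Z(v)$ be the least front containing all rail vertices connected to $v$ by $F$. Let $\Theta(n)$ state that there are at most $3t+3$ rails, an edge set $F$, a set $P$ of at least $n$ rail vertices, and a set $E$ of edges between rail vertices, such that:

- the fronts $Z(v)$ for $v\in P$ form a chain;
- no edge of $E$ crosses $Z(v)$ for two different $v\in P$;
- every front between the least and the greatest $Z(v)$ is crossed by $n$ disjoint edges of $E$.

Then $\Theta(n)$ yields a ladder of size $n$: choose $n$ of the fronts, and let the height of a vertex count those that miss it.

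Conversely, take large ladders with the least possible number of rails. By Lemma 5.1, their windows are connected and meet all rails. Choose many disjoint windows below the top height. Let $F$ consist of the edges inside them, $P$ of one vertex from each, and $E$ of all rungs. This satisfies $\Theta(n)$ for arbitrarily large $n$.

The formula $\neg\Theta(n+1)$ is in MSO extended by positive occurrences of atoms $|X|\le n$. For such formulas, it is decidable whether a single $n$ makes them true on all finite trees [7]. We apply this to trees that encode the graphs of the class, with the vertices as leaves. ∎

## 6 Bounded alignment width makes reachability decidable

**Stratified systems.** A monoid $M\subseteq\mathbb Z^d$ is *normal* if it is the intersection of a subgroup with a rational polyhedral cone. An *$M$-set* is a finite union of translates of $M$.

A *stratified system* has finitely many states $q$, each with a normal monoid $M_q$ and an $M_q$-set as its *guard*. It has finitely many rules $q\leftarrow(a;q_1,\dots,q_m)$, with $a\in\mathbb Z^d$ and $m\ge0$. Consider the graph that leads from the head of each rule to its children. We require that the monoids within each strongly connected component form a chain under inclusion.

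A *run* is a finite tree of rules in which the *value* of each node, the sum of the vectors in its subtree, lies in the guard of its state. Let $R_q$ be the set of values of runs with root state $q$. Appendix A proves:

**Proposition 6.1.** *Given a stratified system, a state $q$ and a set $J$ of coordinates, it is decidable whether for every $B$, some $x\in R_q$ has $x_j\ge B$ for all $j\in J$.*

For $J=\emptyset$, this is nonemptiness of $R_q$. We now prove Theorem 3.4.

**Decompositions as labeled trees.** Color each vertex of $V_x$ by its slot and by its relations to the vertices outside $V_x$. The crossing edges have a cover of size $k$, so boundedly many colors suffice. The colors at the children of $x$ determine the colors at $x$ and the edges between the children.

Label $x$ with this information, its level, and the order in which the slots of its children make up its own. Label leaves also with their actions and relations. The graph is MSO-interpretable in this labeled tree. So we can compute a tree automaton for the aligned $k$-decompositions of models of $\varphi$. We let its states remember the current label.

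**Summaries.** Let $e=2kc$. A vector in $\mathbb N^e$ assigns a pair of counter valuations to each slot. It is a *summary* of $x$ if the actions of each nonempty slot lead from the first valuation to the second without going negative, and each empty slot has the pair $(0,0)$.

The summaries of a leaf form a semilinear set $\Gamma_x$. At an inner node, they arise from summaries $u_i$ of the children through a semilinear relation $\Gamma_x(w,u_1,u_2)$, which identifies valuations at common endpoints of slots. We omit $u_2$ if there is only one child.

For $y$ below $x$, let $\pi_{xy}$ be the linear map that adds the pair of each nonempty slot of $y$ to the slot of $x$ containing it. For $r_i\in\mathbb N^e$, we have:

(†) If $\Gamma_x(w,u_1,u_2)$ holds and $u_i+r_i$ is a summary of the child $x_i$ for each $i$, then $w+\sum_i\pi_{xx_i}(r_i)$ is a summary of $x$.

Indeed, extra tokens needed by a child slot can be supplied at the start of the enclosing slot, and extra tokens it produces can be kept until the end.

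**The stratified system.** There are $k$ *pools* and two *scratch blocks*, each of $e$ coordinates. An automaton state of level $j$ has the guard that pools $1,\dots,j$ are nonnegative and all other blocks are zero. A transition at a node $x$ is simulated in two stages.

1. For each child $x_i$, move an arbitrary part $u_i$ of pool $\lambda(x_i)$ to scratch block $i$.
2. Add up the resulting vectors. For some tuple in $\Gamma_x$, subtract its last components from the scratch blocks and add its first component $w$ to pool $\lambda(x)$.

The guard forces that tuple to be $(w,u_1,u_2)$. Stage 1 uses auxiliary states with guard $\mathbb N^d$. Stage 2 uses an extra child, with unguarded states, that generates a semilinear set. All monoids form a chain.

**Lemma 6.2.** *An accepting state has a run of value zero if and only if there is an execution with sum zero.*

*Proof.* Given an execution, always move the entire pool, which then holds the actual summary.

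Conversely, take a run of value zero. Let $p_x$ be the content of pool $\lambda(x)$ at $x$, and let $r_x$ be the part of it that is not moved. A proper descendant $y$ is *pending* at $x$ if all nodes above $y$, up to and including $x$, have level larger than $\lambda(y)$. We show by induction that each pool $j<\lambda(x)$ holds the sum of the $r_y$ over the pending $y$ of level $j$, and that
$$p_x+\sum_{y\text{ pending at }x}\pi_{xy}(r_y)\quad\text{is a summary of }x.$$

Let $B$ consist of the children of $x$ and the nodes pending at them. Before $w$ is added, pool $j$ holds the sum of the $r_y$ over the $y\in B$ of level $j$. By (†), the vector $w+\sum_{y\in B}\pi_{xy}(r_y)$ is a summary of $x$. There are three cases for $y\in B$.

- If $\lambda(y)>\lambda(x)$, the guard forces $r_y=0$.
- If $\lambda(y)=\lambda(x)$, then (D3) gives $\pi_{xy}(r_y)=r_y$, since $r_y$ vanishes on the empty slots of $y$. These terms and $w$ add up to $p_x$.
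- If $\lambda(y)<\lambda(x)$, then $y$ is pending at $x$.

This proves the claim. At the root, all pools are zero, so zero is a summary. ∎

*Proof of Theorem 3.4.* Add an unconstrained coordinate counting each letter, and a final state whose guard sets all other coordinates to zero. Proposition 6.1 now decides reachability. It also decides whether the numbers of occurrences of given letters are simultaneously unbounded in the language.

By [22], the latter suffices to compute downward closures in any language class that is effectively closed under rational transductions. The languages of systems of bounded alignment width, over all $k$, form such a class. To see this, insert after each vertex a block of new vertices that carry transducer transitions. Replace its leaf by the tree of prefixes of the resulting interval, all in one slot and on a new largest level. The alignment width stays at most $3k$, and MSO can check the transducer run. ∎

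## 7 Application: Multi-pushdown automata with counters

The *rungraph* of an MPDA run has the transitions as vertices, with an edge from each push to its pop [1]. Accepting runs end with empty stacks. A run is *ordered* if it pops stack $j$ only when stacks $1,\dots,j-1$ are empty.

**Lemma 7.1.** *Ordered rungraphs with $s$ stacks have alignment width at most $6^s$.*

*Proof.* For $s=0$, use the tree of prefixes. For $s>0$, cut the run before each pop of stack $s$. Ignoring stack $s$, each segment is an ordered rungraph with $s-1$ stacks. So it has an aligned $k$-decomposition with $k=6^{s-1}$.

For a push $v$ on stack $s$, let $D(v)$ consist of the segment starting with the matching pop and, recursively, of $D(v')$ for all such pushes $v'$ in that segment. For other vertices, put $D(v)=\emptyset$. The sets $D(v)$ for $v$ in a segment follow that segment consecutively, in reverse order. Hence $D(J)=\bigcup_{v\in J}D(v)$ is an interval whenever $J$ is an interval of a segment.

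Modify the decomposition of each segment as follows.

- Extend slots $J_1,\dots,J_k$ by $D(J_1),\dots,D(J_k)$, and increase all levels by one.
- Add a new root of level 1 that holds everything in slot 1.
- Give each leaf $v$ that pushes on stack $s$ two children. One is a new leaf $v$, of level 1 and in slot 1. The other is the new root for $D(v)$.

Nodes from different segments are separated by nodes of level 1, so (D3) holds. Disjoint edges crossing a node's set include at most $4k$ successor edges, $k$ edges of lower stacks and one edge of stack $s$. ∎

*Proof of Theorem 3.6.* Acceptance and the restrictions are MSO-definable on rungraphs. So Lemma 7.1 and Theorem 3.4 settle the ordered case.

A *phase* pops only one stack. In a run with $p$ phases, assign each push–pop edge to a virtual stack numbered by the phase of its pop. This exhibits the rungraph as an ordered one with $p$ stacks. Context-bounded runs are phase-bounded.

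For undecidability, we simulate a two-counter machine using counters $c_j,\bar c_j$ for $j=1,2$. Each round has three parts.

1. Push arbitrarily many tokens of kinds 1 and 2 on the currently empty stack, incrementing $\bar c_j$ for each token of kind $j$.
2. Empty the other stack, decrementing $\bar c_j$ for each token of kind $j$.
3. Simulate one instruction, changing $c_j$ and $\bar c_j$ by opposite amounts. A zero test of $c_j$ is allowed if this round pushed no token of kind $j$.

Since $c_j+\bar c_j$ is the number of tokens of kind $j$ on the stacks, all tests are correct. Every run of the machine can be simulated by pushing enough tokens. Each symbol is popped in the next context of its stack, so the scope is bounded. ∎

## 8 Conclusion

Bounded treewidth alone does not survive the addition of Petri net counters, and ladders are the only reason. Whether a proposed restriction can be combined with unboundedly many finite-state threads is therefore a graph-theoretic question, which Theorem 3.5 answers algorithmically.

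Our decision procedure enumerates invariants and gives no complexity bound. We also leave open the boundary for a single counter, and for dense graphs of bounded clique-width.

## A Stratified systems

We prove Proposition 6.1 using the following standard facts.

- A normal monoid $M$ is finitely generated and equals $(M-M)\cap\operatorname{cone}(M)$.
- On an $M$-set, the relation $y-x\in M$ is a well-quasi-order (wqo). So every subset closed under adding $M$ is an $M$-set.
- An $M$-set meets a translate of a rational subspace $W$ in an $(M\cap W)$-set.
- A rational vector in the relative interior of the closed cone of a monoid $P\subseteq\mathbb Z^d$ has a positive multiple in $P$.

### A.1 Ordering runs

Write $|t|$ for the value of a run $t$. A *context* is a tree of rules with one hole. Its *spine* is the path from the root to the hole, and its *effect* is the sum of its vectors. A context is *enabled* at $x$ if giving the hole the value $x$ satisfies all guards. If the monoids on its spine contain $M$, it is then enabled on all of $x+M$. A *$q$-loop* is a possibly trivial context with root and hole state $q$ whose spine monoids contain $M_q$.

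For a rule $r$ with head $q$ and a $q$-loop $C$, put
$$s=r(s_1,\dots,s_m)\ \le\ t=C[r(t_1,\dots,t_m)]$$
if $s_i\le t_i$ for all $i$ and both $t$ and $r(t_1,\dots,t_m)$ have their values in $|s|+M_q$. Thus $t$ arises from $s$ by inserting a loop at each node. Inserting loops into a $q$-loop gives a $q$-loop, so $\le$ is transitive. By induction along the spine:

**(A1)** If $s\le t$, $C[s]$ is a run, and the spine monoids of $C$ contain $|t|-|s|$, then $C[s]\le C[t]$.

**Lemma A.1.** *The relation $\le$ is a wqo. If $s\le t$ and $s\le u$, then some $w\ge t,u$ has $|w|=|t|+|u|-|s|$.*

*Proof.* For the second claim, write $t=C[t']$ and $u=D[u']$ as in the definition. Combine the children of $t'$ and $u'$ inductively to get a run $w'$ of value $|t'|+|u'|-|s|$. Put $w=C[D[w']]$. The two loops are shifted by $|u|-|s|$ and $|t'|-|s|$, which lie in $M_q$. So $w$ is a run.

We have $t'\le D[w']$, hence $t\le w$ by (A1). Likewise, $u'\le w'$ gives $u\le D[w']$, and inserting $C$ at the root gives $u\le w$.

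For the first claim, let $\Gamma(\mathcal X)$ be the set of runs built from a set $\mathcal X$ of runs by rules with heads in $\Gamma$. We show by induction on $|\Gamma|$ that it is wqo whenever $\mathcal X$ is.

Choose $q\in\Gamma$ whose monoid is least among the states of $\Gamma$ in its component. Let $\Gamma'=\Gamma\setminus\{q\}$, and let $\mathcal Y$ consist of the runs in $\Gamma(\mathcal X)$ with root $q$. As $\Gamma(\mathcal X)=\Gamma'(\mathcal X\cup\mathcal Y)$, it suffices to treat $\mathcal Y$.

Let $s\sqsubseteq t$ be defined like $s\le t$, but without the condition on $|t|$ at the root. Values are wqo, so a set with no infinite $\sqsubseteq$-bad sequence is wqo under $\le$. Suppose $\mathcal Y$ has such a sequence, and choose $t_0,t_1,\dots$ with each term successively of minimal size.

Let $\mathcal Z$ consist of the $z\in\mathcal Y$ with $t_i=C[z]$ for some $i$ and some nontrivial $q$-loop $C$. Then $s\sqsubseteq z$ implies $s\sqsubseteq t_i$. If $\mathcal Z$ had a bad sequence, we could start it at a term with least $i$ and prefix it by $t_0,\dots,t_{i-1}$, contradicting minimality. So $\mathcal Z$ is wqo.

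Almost all $t_i$ lie outside $\mathcal X$, and their children lie in the wqo $\Gamma'(\mathcal X\cup\mathcal Z)$. Hence $t_i\le t_j$ for some $i<j$, a contradiction. ∎

Put $P_s=\{|t|-|s| : t\ge s\}$. Lemma A.1 gives:

**(A2)** $P_s$ is a monoid. If $s\le t$ with difference $\delta$, then $P_s\subseteq P_t$ and $\delta+P_t\subseteq P_s$. So both generate the same group and the same closed cone, also after intersecting with a subspace that contains $\delta$.

### A.2 The cones are polyhedral

**Proposition A.2.** *The closed cone of each $P_t$ is rational polyhedral.*

Add an unguarded state $\top$ with rules $\top\leftarrow(0;q)$ for the old states $q$. It suffices to consider *complete* runs, those with root $\top$.

**Positions and types.** For a system $\mathcal S$, let $\mathcal S^\bullet$ have additional states $q^\bullet$ with the same guards. It also has all rules obtained by bulleting the head and one child of a rule.

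A *position* $\alpha=(t,\nu)$ is a complete run with a node. We view it as a run of $\mathcal S^\bullet$ by inserting an extra rule $q^\bullet\leftarrow(0;q)$, the *mark*, above $\nu$. Thus positions are wqo. If $t\le t'$, then both ends of the loop inserted at $\nu$ give positions above $(t,\nu)$.

Let $P_\alpha$ be the set of differences at the mark between $\alpha$ and larger positions. The construction in Lemma A.1 also adds these differences, so (A2) holds for $P_\alpha$.

Having a common upper bound is an equivalence on positions, with finitely many classes. We call them *types*. For a position $\alpha=(t,\nu)$ of type $\kappa$, with state $q$ and subrun $s$ at $\nu$, define:

- $M_\kappa=M_q$, $\ V_\kappa=\operatorname{span}P_\alpha$ and $O_\kappa=V_\kappa\cap\operatorname{cone}(M_\kappa)$.
- A *$\kappa$-loop* is a $q$-loop cut out of a complete run between two nodes of type $\kappa$.
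- $L_\kappa$ is the closed cone generated by $P_s\cap V_\kappa$ and the effects of all $\kappa$-loops.

By (A2), these depend only on $\kappa$, and values of type $\kappa$ differ by vectors in $V_\kappa\cap(M_\kappa-M_\kappa)$. We have $P_\alpha\subseteq L_\kappa\cap O_\kappa$. Interiors, and the dual cone $L_\kappa^*$, are taken with respect to $V_\kappa$.

Label the nodes of complete runs by their types. The labeled rules that occur form a stratified *typed system*, and embeddings between complete runs respect the labels. A *$\kappa$-cycle* is a nonempty path from $\kappa$ to $\kappa$, going from heads of typed rules to children, on which all monoids contain $M_\kappa$.

**Lemma A.3.** *If $\kappa'$ lies on a $\kappa$-cycle, then $O_\kappa\subseteq O_{\kappa'}$.*

*Proof.* Suppose a downward path in one run ends at some type, and a path in another run starts at that type. A common upper bound of the two positions contains both paths, joined and lengthened by loops.

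Repeating this along the cycle gives a complete run with nodes $\nu_1$ above $\nu_2$ above $\nu_3$, of types $\kappa,\kappa',\kappa$. All monoids between $\nu_1$ and $\nu_3$ contain $M_\kappa$.

The vectors $v$ that lie in $P_\alpha$ for both outer positions span $V_\kappa$. Given such a $v$, enlarge the subrun at $\nu_3$ by $v$, shift the path up to $\nu_1$ using (A1), and enlarge the context above $\nu_1$ by $v$. This enlarges the position $\nu_2$ by $v$. Hence $V_\kappa\subseteq V_{\kappa'}$. ∎

For a typed rule $r$ with head $\kappa$ and children $\kappa_i$, let $Z_r$ be the polyhedral cone of tuples $(v_i)\in\prod_iO_{\kappa_i}$ with $\sum_iv_i\in O_\kappa$.

**Lemma A.4.** *For every $\ell\in L_\kappa^*$ there are $\ell_i\in L_{\kappa_i}^*$ with $\ell(\sum_iv_i)\ge\sum_i\ell_i(v_i)$ on $Z_r$.*

*Proof.* Let $L=\prod_iL_{\kappa_i}$. We show that $Z_r$ meets the interior of $L$, and that $\ell(\sum_i v_i)\ge0$ at the rational points of this intersection. The lemma then follows from the duality formula $(Z_r\cap L)^*=Z_r^*+L^*$.

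Fix an occurrence of $r$ with child runs $s_i$ at positions $\alpha_i$. For each $i$, choose a position above $\alpha_i$ whose difference $g_i$ is interior to the cone of $P_{\alpha_i}$. It enlarges the children by a tuple $f^i\in Z_r$ with $f^i_j\in P_{s_j}\cap V_{\kappa_j}$.

Here $f^i_i$ is $g_i$ plus the effect of the $\kappa_i$-loop $C_i$ inserted above the mark. So it is interior to $L_{\kappa_i}$. Hence $f=\sum_if^i$ lies in $Z_r$ and in the interior of $L$.

Let $v$ be a rational point of the intersection, and let $\epsilon>0$ be rational. We claim that a multiple of $v_i+\epsilon f^i_i$ lies in $P_{s_i}$. Scale $v_i$ and $\epsilon$ together so that $\epsilon$ is an integer, $v_i\in M_{\kappa_i}$, and
$$v_i=p+e_1+\dots+e_b,$$
where $p\in P_{s_i}\cap V_{\kappa_i}$ and the $e_j$ are effects of $\kappa_i$-loops.

Start from a run above $s_i$ with difference $n(p+\epsilon g_i)$, and apply these loops in $n$ rounds. After $a$ rounds, the difference is $(n-a)p+av_i+n\epsilon g_i$. Within a round, it deviates from this by a bounded vector of $V_{\kappa_i}$. Since $g_i$ is interior to $O_{\kappa_i}$ and $M_{\kappa_i}$ is normal, all loops are enabled for large $n$.

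Now apply $C_i$ exactly $n\epsilon$ times. It is enabled at $|s_i|+g_i$, and each application replaces one $g_i$ by $f^i_i$. The resulting run lies above $s_i$, with difference $n(v_i+\epsilon f^i_i)$. This proves the claim.

So a multiple of $v+\epsilon f$ lies in $\prod_iP_{s_i}$ and has its sum in $M_\kappa$. Applying $r$ to the enlarged children shows that this sum lies in $L_\kappa$. Now let $\epsilon\to0$. ∎

*Proof of Proposition A.2.* Let $\kappa_0$ be the type of the root of $t$. Then $L_{\kappa_0}$ is the closed cone of $P_t$. We describe its dual by finitely many rational constraints.

Let $\Xi$ be the set of typed paths from $\kappa_0$ that contain no cycle. Every infinite path contains a cycle, namely at a type with least monoid among those visited infinitely often. So $\Xi$ is finite.

For $\xi\in\Xi$, let $\xi\cdot(r,i)\in\Xi$ be its extension by child $i$ of rule $r$, with a final cycle deleted if one arises. We extend this notation to paths.

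For each $\kappa$, consider the typed runs $C[s]$ that are subruns of complete runs, where $C$ is a nontrivial $\kappa$-loop and the mark is at its hole. By Lemma A.1, they have a finite basis. Call the loops in this basis *basic*.

A *certificate* assigns to each $\xi\in\Xi$, ending in $\kappa$, a linear form $\ell_\xi$ on $V_\kappa$ such that:

- **(C1)** $\ell_\xi(\sum_iv_i)\ge\sum_i\ell_{\xi\cdot(r,i)}(v_i)$ on $Z_r$, for each rule $r$ with head $\kappa$;
- **(C2)** $\ell_\xi$ is nonnegative on the effects of basic $\kappa$-loops;
- **(C3)** $\ell_{\xi\cdot\pi}=\ell_\xi$ for each $\kappa$-cycle $\pi$.

Certificates form a rational polyhedral cone. We show that its projection to the empty path is $L_{\kappa_0}^*$.

**Every $\ell\in L_{\kappa_0}^*$ has a certificate.** Order the forms in $L_\kappa^*$ pointwise on $O_\kappa$. Those below a given form make up a compact set, as $P_\alpha$ spans $V_\kappa$. Minimizing the value at an interior point of $O_\kappa$ yields a minimal form below it.

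Starting from $\ell$, assign forms along $\Xi$ by Lemma A.4, each time decreasing them to minimal ones. By Lemma A.3, a vector of $O_\kappa$ can be passed down a $\kappa$-cycle with all other children set to zero. So the forms can only decrease on $O_\kappa$ along the cycle, and by minimality they return to the same form. This gives (C1) where a cycle is deleted, and then (C3). Condition (C2) holds because $\ell_\xi\in L_\kappa^*$.

**Every certificate is sound.** We first show that $\ell_\xi$ is nonnegative on the effect of every $\kappa$-loop $C$, by induction on the size of $C$. If $C$ is nontrivial, choose a basis element $C_0[s_0]\le C[s]$. The loops inserted into $C_0$ are smaller than $C$, so the induction hypothesis applies to them.

Label the nodes of $C_0$ by elements of $\Xi$, starting with $\xi$. At each node, the upper difference is the effect of the inserted loop plus the sum of the children's differences, and the latter form a tuple in $Z_r$.

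Let $\delta$ and $\delta'$ be the differences at the root and at the mark. Applying (C1) from the leaves upward, and then (C3), gives $\ell_\xi(\delta)\ge\ell_\xi(\delta')$. The effect of $C$ is that of $C_0$ plus $\delta-\delta'$, so (C2) completes the induction.

The same calculation, applied to $t\le t'$, shows that the form at the empty path is nonnegative on $P_t$. ∎

### A.3 Definable sets

Call a set *definable* if it is the image of some $R_q$ under an integer linear map. A *configuration* is a state with a value in its guard. Sets of configurations are treated state by state.

**Lemma A.5.**

- (a) *Semilinear sets are definable. Definable sets are closed under union, product, intersection and projection.*
- (b) *The sets $R_q$ remain definable if states have definable sets of* inputs*, that is, values allowed at leaves.*
- (c) *The relation between hole and root configurations of enabled contexts, with spines in a given set of states, is definable.*
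- (d) *Each set $|t|+P_t$ is definable.*

*Proof.* (a) Semilinear sets need only unguarded states. For unions and products, place two systems in separate coordinates. A semilinear set is a finite union of translates of normal monoids, so intersecting with it needs only new root states. The rest follows.

(b) For an input set $f(R'_p)$, run its system in fresh coordinates. Continue in an unguarded state with loops $\pm(f(e_i),-e_i)$, where the $e_i$ are the unit vectors. Require the fresh coordinates to be zero in all old states. The old components are unchanged. We eliminate inputs in this way whenever we use the order on runs.

(c) In $\mathcal S^\bullet$, keep only the permitted bulleted states. Add $d$ coordinates that are unconstrained in bulleted states and zero elsewhere. Give the bulleted hole state the inputs $(x,x)$ for $x$ in its guard.

(d) This follows from (a), (c) and the definition of $\le$, by induction on $t$. ∎

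For a monoid $P$ with rational polyhedral closed cone, let $\operatorname{lin}(P)$ be the intersection of $P-P$ with that cone. This is a normal monoid $Q$. Its *facets* are integer linear forms $\phi_i$, each nonnegative and not identically zero on $Q$, that cut out its cone within its span.

**Lemma A.6.** *Let $X$ be definable.*

- (a) *$X$ is a finite union of sets $b+P$, where $P$ is a monoid with rational polyhedral closed cone. In particular, $X$ generates a rational polyhedral closed cone.*
- (b) *If linear forms $\phi_i$ are simultaneously unbounded above on $X$, then $X$ contains a ray $x+\mathbb Nu$ with all $\phi_i(u)>0$.*
- (c) *Let $b+P$ be a set of the kind in (a) that is disjoint from $X$. For some $N$, no point of $X\cap(b+\operatorname{lin}P)$ has all facets at least $N$.*
- (d) *If $Y$ is definable and disjoint from $X$, then some semilinear superset of $X$ is disjoint from $Y$.*

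*Proof.* Part (a) follows from Lemma A.1 and Proposition A.2. For (b), take a point at which each $\phi_i$ exceeds its value at every $b$, and subtract the $b$ of its piece.

If (c) fails, then (b) gives a ray $x+\mathbb Nu$ in $X\cap(b+\operatorname{lin}P)$ with $u$ interior to the cone of $P$. Write $x-b=p_1-p_2$ with $p_1,p_2\in P$. As $u-\epsilon p_2$ is interior for small $\epsilon$, some $nu$ lies in $p_2+P$. Then $x+nu\in b+P$, a contradiction.

For (d), apply (c) to $Y$ and each piece of $X$. This gives a semilinear set that is disjoint from $Y$ and covers $X$ except for a definable remainder. The remainder lies in finitely many affine spaces of smaller dimension than the largest piece of $X$. Conclude by induction on that dimension. ∎

### A.4 Invariants

An *invariant* is a set of configurations that contains the inputs and is closed under the rules.

**Proposition A.7.** *In a stratified system with definable inputs, every semilinear superset $S$ of the reachable configurations contains a semilinear invariant.*

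This implies Proposition 6.1. A negative answer is witnessed by a bound $B$ and a semilinear invariant, which can be checked in Presburger arithmetic. By Lemma A.1, a positive answer is witnessed by runs $s\le t$ with root $q$ whose difference is positive on $J$. We enumerate both kinds of witness.

To prove Proposition A.7, count the distinct monoids in each component that contains a cycle. We use induction on the multiset of these numbers.

**Acyclic systems.** Process heads before their children. For a rule with head $q$, replace the sets $R_{q_i}$ one at a time by semilinear supersets $S_i$, maintaining that the rule leads into $S$. At each step, the $i$-th arguments that would violate this form a definable set disjoint from $R_{q_i}$, so Lemma A.6(d) applies. Then intersect $S$ at state $q_i$ with $S_i$.

**Cutting a component.** Let $\Omega$ be a component with a cycle, and let $M$ be its least monoid. Call the states of $\Omega$ with monoid $M$ *outer*. Let $R$ be the set of reachable outer configurations.

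For a definable set $Y$ of outer configurations, obtain $\mathcal S[Y]$ as follows. Each outer state $q$ hands its rules and inputs to a new state $\hat q$, and takes its own inputs from $Y$. The induction hypothesis applies to $\mathcal S[Y]$.

A *step* is a run of some $\mathcal S[Y]$ with root $\hat q$. Its *premises* are its outer leaves, and its *conclusion* is its root configuration without the hat.

Write $c\to_Uc'$ if some step has conclusion $c'$, one premise $c$, and all other premises in $U$. This relation is preserved by adding a vector of $M$ to both sides. We write $\to$ for $\to_R$, and $\operatorname{post}^*$ for closure under $\to$.

**(T)** For every semilinear relation $T\supseteq{\to}$ there is a semilinear $U\supseteq R$ with ${\to_U}\subseteq T$.

To see this, apply the construction of Lemma A.5(c) to $\mathcal S[R]$, bulleting only $\Omega$ and the states $\hat q$. The new components have fewer monoids than $\Omega$. So induction gives an invariant that satisfies $T$ at the states $\hat q^\bullet$. Let $U$ be its part at the unbulleted outer states, intersected over all choices of hole state.

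**Attractors.** An *attractor* is a pair $(A,U)$ of semilinear sets of outer configurations, with $R\cup A\subseteq U$, such that every step with all premises in $U$ and some premise in $A$ has its conclusion in $A$. In particular, $A$ is closed under $\to$.

**Lemma A.8.** *Let $(A,U)$ be an attractor, and let $Y\subseteq R$ be definable and closed under $\to$. Suppose the values of $Y\setminus A$ lie in finitely many translates of a rational subspace $W$. Then some attractor $(A',U')$ has $A\cup Y\subseteq A'$ and $U'\subseteq U$.*

The lemma completes the proof of Proposition A.7. Take a semilinear invariant of $\mathcal S[R]$ that lies in $S$ on the old states, and let $U$ be its outer part. Apply the lemma to $(\emptyset,U)$ and $Y=R$, with $W$ the whole space. This gives a semilinear $A$ with $R\subseteq A\subseteq U$.

Every step with premises in $A$ concludes in $A$; a step without premises concludes in $R$. Hence $\mathcal S[A]$ stays within $S$ on the old states, and within $A$ on the outer and hatted states. By induction, it has a semilinear invariant with the same properties. Deleting the hatted states gives an invariant of $\mathcal S$.

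*Proof of Lemma A.8.* We use induction on $\dim W$.

**Step 1: reduction to one cone.** Let $H$ be the set of outer configurations with values in the given translates. In $\mathcal S^\bullet$, give the bulleted outer states the guard $H$, the monoid $M\cap W$ and the inputs $Y\cap H$. They reach exactly $Y\cap H$.

A finite basis of their runs writes $Y\cap H$ as a union of definable sets $Y_j=c_j+P_j$. Put $Q_j=\operatorname{lin}(P_j)\subseteq M\cap W$. By (A1) and (A2), every $\to$-successor of an element of $Y_j$ lies in $A$ or in some $Y_{j'}$ with $Q_j\subseteq Q_{j'}$.

Draw an edge from $j$ to $j'$ if $Q_j\subseteq Q_{j'}$ and $\to$ leads from $Y_j$ to $Y_{j'}$. We absorb the strongly connected components of this graph one at a time, sinks first. So consider one component. Its monoids all equal one $Q$, with facets $\phi_1,\dots,\phi_k$. Let $Y'$ be the union of its sets $Y_j$. Then $Y'\cup A$ is closed under $\to$.

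Let $D$ be the union of the sets $c_j+Q$ of the component, and let $\Rightarrow$ be the restriction of $\to$ to $D$. The relation $\Rightarrow^*$ is definable, by the construction of Lemma A.5(c) with guard $D$ at the bulleted outer states. Put
$$X_N=\{c\in D:\phi_i(c)\ge N\text{ for all }i\},\qquad F_N=\{c : x\Rightarrow^*c\text{ for some }x\in X_N\}.$$
Each $F_N$ is closed under adding $Q$, so it is a $Q$-set. Moreover:

**(S)** Every semilinear superset of $\operatorname{post}^*(Y')$ contains $\operatorname{post}^*(X_N)$ for large $N$.

Indeed, the configurations from which $\to^*$ leaves that superset form a definable set disjoint from $Y'$, and Lemma A.6(c) applies.

**Step 2: absorbing some $X_N$.** Partition $D$ into finitely many *cells*, by state and by coset of $Q-Q$. Let $E_{\gamma\gamma'}$ be the definable set of effects of $\Rightarrow$-paths from cell $\gamma$ to cell $\gamma'$.

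Two configurations in one cell can be made equal by adding vectors of $Q$. Hence $E_{\gamma\gamma'}+E_{\gamma'\gamma''}\subseteq E_{\gamma\gamma''}$. By strong connectivity, all these sets are nonempty. It follows that the closed cone of the monoid $E_{\gamma\gamma}+Q$ does not depend on $\gamma$. It is polyhedral by Lemma A.6(a), and it has the same span as $Q$.

Let $\ell_1,\ell_2,\dots$ be its facets, and fix a cell $\gamma_0$. For $c\in\gamma$, put
$$h_i(c)=\ell_i(c)+\min\ell_i(E_{\gamma\gamma_0}).$$
The minimum exists because a fixed return path closes every path to a cycle. Each $h_i$ is nondecreasing along $\Rightarrow$.

Fix generators $u_1,u_2,\dots$ of $Q$, and let $g$ be their sum. Call a set $J$ of indices *good* if $u_J=\sum_{j\in J}u_j$ has $\ell_i(u_J)>0$ for all $i$. Then $u_J-\epsilon g$ is interior to the above cone for small $\epsilon$. So there is one $a\ge1$ such that, for all good $J$ and all $\gamma$,
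$$a\,u_J=e+w\quad\text{for some }e\in E_{\gamma\gamma}\text{ and }w\in g+Q.$$

Choose $N_1\ge0$ so that paths with these finitely many effects $e$ can start anywhere in the respective $\gamma\cap X_{N_1}$. By (S), we may also assume $\operatorname{post}^*(X_{N_1})\subseteq D\cup A$.

For $x\in X_{N_1}$, repeating such a path $N$ times leads from $x+Nw\in X_N$ to $x+Na\,u_J$. Hence
$$F_{N_1}+Na\,u_J\subseteq F_N\quad\text{for all good }J.\tag{2}$$

Put $A_K=\{c\in F_{N_1}:h_i(c)\ge K\text{ for all }i\}$. This family is Presburger-definable with parameter $K$, and it has three properties.

- *Each $A\cup A_K$ is closed under $\to$.* This follows from the choice of $N_1$ and the monotonicity of the $h_i$.
- *Each $A_K$ contains some $X_N$.* Indeed, $\ell_i(g)>0$ for all $i$, and for every $b$ we have $X_N\subseteq D+bg$ once $N$ is large.
- *Each $F_N$ contains some $A_K$.* Write $c\in A_K$ as $c^*+\sum_jn_ju_j$, with $c^*$ from a fixed finite basis of $F_{N_1}$. Let $J=\{j:n_j\ge Na\}$. If $J$ is not good, then some $h_i(c)$ is bounded independently of $K$. So $J$ is good for large $K$, and (2) applies.

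Apply (T) to the semilinear relation
$$T=\{(c,c'):\text{for all }K,\ c\in A\cup A_K\text{ implies }c'\in A\cup A_K\}.$$
This gives $U_1\supseteq R$, which we may take inside $U$. By (S) and the third property, $A_K\subseteq U_1$ for some $K$.

Then $(A_1,A\cup U_1)$ with $A_1=A\cup A_K$ is an attractor. A step with a premise in $A$ is covered by the old attractor, and any other step with a premise in $A_K$ is covered by $T$. By the second property, $A_1$ contains some $X_N$.

**Step 3: absorbing the rest.** If $k=0$, then $X_N=D$ and we are done. Otherwise, consider the definable set of tuples in $D^k$ with
$$x_1\Rightarrow^*\dots\Rightarrow^*x_k\notin A_1.$$
We claim that there is a $B$ such that every such tuple has $\phi_i(x_i)\le B$ for some $i$.

If not, Lemma A.6(b) gives a ray of such tuples $(x_i+nv_i)_i$ with all $\phi_i(v_i)>0$. Passing to a multiple, we have $v_i\in Q$. Shifting the path from $x_i+inv_i$ to $x_{i+1}+inv_{i+1}$ gives
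$$x_i+n(iv_i+v_{i+1}+\dots+v_k)\ \Rightarrow^*\ x_{i+1}+n\big((i+1)v_{i+1}+v_{i+2}+\dots+v_k\big).$$
Hence $x_1+n\sum_iv_i\Rightarrow^*x_k+nkv_k$. For large $n$, the left side lies in $X_N\subseteq A_1$, while the right side lies outside $A_1$. This contradiction proves the claim.

Let $D_i=\{c\in D:\phi_i(c)\le B\}$, and put
$$Z_0=\operatorname{post}^*(Y'),\qquad Z_i=\operatorname{post}^*(Z_{i-1}\setminus D_i).$$
These are definable subsets of $R$ that are closed under $\to$. A path from $Y'$ that ends outside $A_1$ stays in $Y'\subseteq D$. So the claim gives $Z_k\subseteq A_1$.

Finally, $Z_{i-1}\setminus Z_i\subseteq D_i$, and the values of $D_i$ lie in finitely many translates of $\operatorname{span}(Q)\cap\ker\phi_i$. This space has smaller dimension than $W$. The induction hypothesis therefore absorbs $Z_{k-1},\dots,Z_0$ in turn, and $Z_0\supseteq Y'$. ∎
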